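\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bA}{\boldsymbol{A}}

\title{Gossiping and Leader Election in Undirected Radio Networks: An Optimal Design via Group Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Leader election and gossiping are basic tasks in radio networks of unknown topology. Consider deterministic algorithms for undirected networks with $n$ nodes, polynomially bounded labels and no collision detection. For both tasks, the best known running time is $O(n\log^{3/2}n\sqrt{\log\log n})$, due to Chlebus, Kowalski and Pelc (2012). The best known lower bound is $\Omega(n\log n)$.

One obstacle is that a node cannot tell whether its neighbors have heard it. We treat this question as a group test in which defective items are sometimes inactive. A suitable test matrix bounds the number of inactive contacts, and a threshold decoder then certifies delivery without error.

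In this work we close the gap, for every label range. With labels in $\{1,\dots,N\}$, both tasks take $\Theta(n\log(2N/n))$ steps. This is $\Theta(n\log n)$ for $N=n^c$ with $c>1$, and $\Theta(n)$ for $N=O(n)$. Within the same time, every node learns the entire network.
\end{abstract}

\begin{IEEEkeywords}
Radio networks, gossiping, leader election, group testing, disjunct matrices.
\end{IEEEkeywords}

\section{Introduction}

\IEEEPARstart{D}{evices} that share a wireless medium must coordinate in order to communicate, but they must also communicate in order to coordinate. The ad hoc radio network is the standard model of this difficulty. Each node starts with its own label and no knowledge of its neighbors. A message is received only when exactly one neighbor transmits, and a collision sounds the same as silence.

Two tasks measure the cost of getting organized in this model. In \emph{leader election}, exactly one node must be singled out. In \emph{gossiping}, every node holds a rumor that must reach all other nodes. Suppose that the network is undirected and has $n$ nodes, whose labels are at most $N=n^{O(1)}$. Both tasks can be solved deterministically in $O(n\log^{3/2}n\sqrt{\log\log n})$ steps~\cite{CKP}, and both require $\Omega(n\log n)$ steps in the worst case~\cite{KP13}.

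In this work, we show that the exact order is
\[
  \Theta\bigl(n\log(2N/n)\bigr)
\]
for all $N\ge n$. Our contribution is the upper bound. The lower bound follows from a known counting argument and holds already for complete graphs. Hence an unknown multi-hop topology costs only a constant factor more than a single shared channel.

The starting point is an idea of Cheraghchi, Hormati, Karbasi and Vetterli~\cite{CHKV}. They study group tests in which a defective item may be \emph{inactive}, so that a pool containing it still tests negative. They bound the number of inactive contacts of each item by a parameter $e$ and treat these contacts as adversarial. A random matrix of density $\alpha/K$, where $K$ is the number of defectives, then gives each item more than $e$ tests that the other defectives cannot disturb. Decoding amounts to comparing a count with $e$.

The same situation arises in a radio network. After a node transmits, it can run a group test on its neighbors, where a neighbor is defective if it missed the transmission. A neighbor that is running its own test at that moment is inactive. We arrange that each neighbor is inactive at most $e$ times, so that $e+1$ negative outcomes certify delivery. Certified nodes stop competing for the channel, and all nodes learn their neighbors in $O(n\log(2N/n))$ steps.

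This does not yet solve gossiping, because we can afford only a constant number of such rounds between neighbors. We show that a constant number is enough to build a collision-free schedule. Around nodes of high degree, a single token circulates. Elsewhere, each node transmits with a period proportional to the size of its surroundings. Under this schedule every rumor reaches every node in $44n$ steps.

The paper is organized as follows. Section~\ref{sec:related} reviews earlier work, and Section~\ref{sec:problem} states the model and the main theorem. Section~\ref{sec:discovery} solves neighbor discovery, given suitable test matrices. Section~\ref{sec:design} constructs these matrices and proves the lower bound. Section~\ref{sec:system} assembles the full algorithm, and Section~\ref{sec:conclusion} concludes.

\section{Related Work}\label{sec:related}

For undirected networks with labels of size $O(n)$, Chlebus et al.~\cite{CGGPR} obtained linear-time broadcasting from a round robin followed by a token traversal. That method needs a distinguished node to start the token, and the round robin takes $N$ steps. For large labels, G\k{a}sieniec, Pagourtzis, Potapov and Radzik~\cite{GPPR} gave a gossiping algorithm that is linear up to polylogarithmic factors. Vaya~\cite{Vaya} obtained $O(n\log^2 n\log\log n)$. Chlebus, Kowalski and Pelc~\cite{CKP} then obtained $O(n\log^{3/2}n\sqrt{\log\log n})$ for leader election and gossiping, and showed that randomized algorithms need $\Theta(n)$ expected time. Czumaj and Davies~\cite{CD} list this deterministic bound as the best one for leader election in undirected networks, and we know of no later improvement.

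On the other side, Kowalski and Pelc~\cite{KP13} proved the $\Omega(n\log n)$ lower bound. They also showed that collision detection brings the cost of leader election down to $\Theta(n)$. Lower bounds of the form $\Omega(K\log(N/K))$ for selective families are due to Clementi, Monti and Silvestri~\cite{CMS}. Our Proposition~\ref{prop:lower} adapts the parity argument for such bounds (see also~\cite{CDK}) and is included to cover all $N$.

Several of our tools have earlier sources besides~\cite{CHKV}. Matrices that isolate many members of every small set are known as selectors~\cite{CGR,DGV}. Running them in geometrically decreasing sizes, while successful stations withdraw, is the method of Koml\'os and Greenberg~\cite{KG}. On their single-hop channel a station is told when it succeeds, whereas we have to produce this feedback. Using a known neighbor to detect collisions is the Echo technique of Kowalski and Pelc~\cite{KP05}. Letting negative acknowledgments destroy the acknowledgment of a designated receiver appears in multicast protocols~\cite{KK}. We also use elimination among competing tokens~\cite{KKM}, the color reduction of Linial~\cite{Linial}, and periodic scheduling with powers of two~\cite{Pinwheel}.

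\section{Problem Definition}\label{sec:problem}

The network is a connected undirected graph $G$ with at most $n$ nodes. The nodes have distinct labels in $[N]=\{1,\dots,N\}$, and we identify a node with its label. Initially each node knows only $n$, $N$, its label and its rumor.

All nodes start together and work in synchronous steps. In each step a node either transmits or listens. A listening node receives a message if exactly one of its neighbors transmits. Otherwise it receives nothing, and it cannot distinguish a collision from silence. A transmitting node receives nothing. As is usual for gossiping, message length and local computation are unrestricted. Every message includes the label of its sender.

In leader election, exactly one node must declare itself the leader. In gossiping, every node must learn all rumors. Gossiping with labels as rumors solves leader election, since the smallest label can be elected.

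Our basic operation is a \emph{test}, which takes two steps. Some nodes act as \emph{callers}. Each caller has chosen one neighbor, whose label it knows, as its \emph{helper}.
\begin{enumerate}
\item Every caller transmits the label of its helper. All other nodes listen.
\item Every caller listens. A non-caller that received its own label in the first step transmits an \emph{acknowledgment}. A non-caller that received nothing transmits a \emph{complaint}. The remaining nodes listen.
\end{enumerate}

\noindent\textbf{Example.} Consider the path $1-2-3-4$, and let node $2$ call with helper $1$. If it is the only caller, nodes $1$ and $3$ hear it, and it receives an acknowledgment. If node $4$ calls too, then node $3$ hears nothing and complains, which destroys the acknowledgment. Now suppose that the callers are $2$ and $3$. Node $3$ again misses the message of node $2$, but it listens in the second step and does not complain. Node $2$ receives an acknowledgment although its message was not delivered. In the language of~\cite{CHKV}, node $3$ is defective but inactive.

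\medskip
Our main result is the following. Logarithms are to base two.

\begin{theorem}\label{thm:main}
Let $2\le n\le N$. There is a deterministic algorithm that solves gossiping and leader election in $O(n\log(2N/n))$ steps. At its end, every node knows $G$. Conversely, every deterministic algorithm for either task needs at least $\lfloor n/4\rfloor\log(2N/n)$ steps on some network.
\end{theorem}

For $1\le K\le N$, write $f(K)=K\log(2N/K)$. We use two elementary estimates. If $K_j=\lfloor K/2^j\rfloor\ge1$, then $f(K_j)\le K2^{-j}(\log(2N/K)+j+1)$. Therefore
\begin{equation}\label{eq:sum}
  \sum_{j\ge 0:\,K_j\ge1} f(K_j)=O(f(K)).
\end{equation}
Also, $\log(2N)=\log(2N/n)+\log n$, so for every fixed $\delta>0$,
\begin{equation}\label{eq:slack}
  n^{1-\delta}\log(2N)=O(f(n)).
\end{equation}

{\it Remark:} Every part of the algorithm has a fixed length that depends only on $n$ and $N$, so all nodes know which part is running. We assume that $G$ has at least two nodes. A node that has heard nobody by the end of Section~\ref{sec:discovery} can conclude that it is alone.

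\section{Neighbor Discovery}\label{sec:discovery}

Consider a boolean matrix whose columns are indexed by $[N]$, and a set $S$ of columns. A row is \emph{private} to $v\in S$ if it has a one in column $v$ and zeros in the other columns of $S$. In a $(K,e)$-disjunct matrix~\cite{CHKV}, every member of a set of at most $K+1$ columns has more than $e$ private rows. The design of such matrices in~\cite{CHKV} has a number of rows quadratic in $K$, which is too large for us. We therefore require many private rows for only half of the columns, and keep a worst-case condition for pairs.

\begin{definition}\label{def:isolating}
A boolean matrix with $N$ columns is \emph{$(K,e)$-isolating} if the following two conditions hold.
\begin{enumerate}
\item[(i)] In every set $S$ of at most $K$ columns, fewer than $K/2$ members have at most $e$ private rows.
\item[(ii)] Any two distinct columns have a common one in at most $e$ rows.
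\end{enumerate}
\end{definition}

Theorem~\ref{thm:matrix} below provides, for every $K\in[N]$, a $(K,e_K)$-isolating matrix $\bA_K$ with $O(f(K))$ rows. All nodes use the same matrices, say the lexicographically first ones with the parameters given there.

We apply these matrices in a \emph{cascade} with size $K$ and width $w$. A cascade starts with a set of nodes called \emph{contenders}. It goes through the rows of $\bA_K,\bA_{\lfloor K/2\rfloor},\dots,\bA_1$ and allots $w$ steps to each row. A contender $v$ makes an \emph{attempt} in each row where column $v$ has a one. At the end of a matrix a contender may \emph{withdraw}, after which it makes no further attempts.

\begin{proposition}\label{prop:cascade}
A cascade takes $O(wf(K))$ steps. Suppose that it starts with at most $K$ contenders. Suppose also that a contender withdraws after $\bA_k$ whenever it made the only attempt in more than $e_k$ rows of $\bA_k$. Then all contenders withdraw.
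\end{proposition}

\begin{IEEEproof}
The running time follows from~\eqref{eq:sum}. If at most $k$ contenders remain before $\bA_k$, then condition~(i) shows that fewer than $k/2$ remain after it. By induction, none remains after $\bA_1$.
\end{IEEEproof}

\subsection{Threshold Decoder}

The procedure $\textsc{Confirm}(K)$ is a cascade of size $K$ and width two, in which every contender has a helper. Each row is a test whose callers are the contenders that make an attempt. All other nodes of the network act as non-callers.

\medskip
\noindent\textbf{Threshold decoder:} A contender becomes \emph{confirmed}, and withdraws, if it receives more than $e_k$ acknowledgments during a single matrix $\bA_k$.

\begin{proposition}\label{prop:confirm}
A confirmed node has been heard by all of its neighbors, regardless of the number of contenders. If there are at most $K$ contenders, then $\textsc{Confirm}(K)$ confirms all of them.
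\end{proposition}

\begin{IEEEproof}
Let $u$ be confirmed during $\bA_k$, and let $v$ be a neighbor of $u$. By condition~(ii), $u$ and $v$ are both callers in at most $e_k$ rows. Hence there is a test in which $u$ received an acknowledgment and $v$ was not a caller. In this test $v$ did not complain, since a complaint would have prevented that reception. Thus $v$ received a message in the first step. Its neighbor $u$ transmitted in that step, so the message came from $u$.

If $u$ is the only caller in a test, then all its neighbors hear it. Among them only the helper transmits in the second step, so $u$ receives an acknowledgment. The second claim now follows from Proposition~\ref{prop:cascade}.
\end{IEEEproof}

\subsection{Finding Helpers}

Initially no node knows a neighbor, so no node has a helper. A node that is heard by others can obtain one by waiting until those others are confirmed.

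\begin{proposition}\label{prop:discovery}
In $O(f(n))$ steps, every node can be confirmed. In particular, every node learns the labels of all its neighbors.
\end{proposition}

\begin{IEEEproof}
For $K=n,\lfloor n/2\rfloor,\dots,1$, perform the following round.
\begin{enumerate}
\item[(a)] Go through the rows of $\bA_K$, one per step. Each unconfirmed node transmits in the rows where its column has a one.
\item[(b)] Run $\textsc{Confirm}(K)$. The contenders are the unconfirmed nodes that have heard some neighbor so far, and each uses such a neighbor as its helper.
\item[(c)] Repeat (b) once, with the updated set of contenders.
\end{enumerate}
Suppose that at most $K$ nodes are unconfirmed when the round starts. Let $v$ be one of them that has a private row in~(a). All neighbors of $v$ hear it in that row.

Take any neighbor $u$ of $v$. Either $u$ is already confirmed, or it is a contender in~(b). In both cases $u$ is confirmed by the end of~(b), so $v$ has heard $u$ by then. Consequently $v$ is confirmed by the end of~(c).

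By condition~(i), fewer than $K/2$ nodes remain unconfirmed. By induction, none remains after the last round. Each round takes $O(f(K))$ steps, and~\eqref{eq:sum} bounds the total.
\end{IEEEproof}

Once this procedure has ended, it can be replayed with new messages. Each node transmits in exactly the steps in which it transmitted before. Receptions depend only on who transmits, so every node delivers its new message to all its neighbors. We call such a replay an \emph{exchange}. It takes $O(f(n))$ steps.

\section{Probabilistic Design}\label{sec:design}

We construct the matrices as in~\cite{CHKV}, with independent entries of density $\alpha/K$. The number of private rows of a column is roughly linear in $\alpha$, while the overlap of two columns is quadratic in $\alpha$. A small constant $\alpha$ therefore leaves room for a threshold between the two.

\begin{theorem}\label{thm:matrix}
For every $K\in[N]$ there are an integer $e\ge0$ and a $(K,e)$-isolating matrix with $O(K\log(2N/K))$ rows.
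\end{theorem}

\begin{IEEEproof}
Set
\[
 \ell=\lceil\log(2N/K)\rceil,\quad t=12\ell,\quad e=t-1,\quad \alpha=1/100.
\]
Take $M=8Kt/\alpha$ rows, and let each entry be one independently with probability $q=\alpha/K$.

For condition~(i) it suffices to consider $|S|=K$, since enlarging $S$ can only destroy private rows. Fix such an $S$ and a subset $H\subseteq S$ of size $\lceil K/2\rceil$. A given row is private to some member of $H$ with probability
\[
 |H|\,q(1-q)^{K-1}\ge\frac{\alpha}{2}(1-\alpha)\ge\frac{\alpha}{4}.
\]
The number of such rows is binomial with mean $\mu\ge 2Kt$. If every member of $H$ has at most $e$ private rows, then this number is below $\mu/2$. By the Chernoff bound, that event has probability at most
\[
 \exp(-\mu/8)\le\exp(-3K\ell).
\]
The number of pairs $(S,H)$ is at most
\[
 \binom NK2^K\le \exp(K)\,(2N/K)^K\le\exp(2K\ell).
\]
Thus condition~(i) fails with probability at most $\exp(-1)<1/2$.

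Two fixed columns have at least $t$ common ones with probability at most
\[
 \binom Mt q^{2t}\le\Bigl(\frac{3Mq^2}{t}\Bigr)^t
 =\Bigl(\frac{24\alpha}{K}\Bigr)^t\le(2K)^{-t}.
\]
Since $(2K)^\ell\ge2^\ell K\ge2N$, this is at most $(2N)^{-12}$. There are fewer than $N^2$ pairs of columns, so condition~(ii) also fails with probability less than $1/2$. Hence some matrix satisfies both conditions.
\end{IEEEproof}

The next proposition shows that no algorithm can improve on the order $f(n)$.

\begin{proposition}\label{prop:lower}
Every deterministic algorithm for leader election or gossiping needs at least $\lfloor n/4\rfloor\log(2N/n)$ steps on some complete graph with at most $n$ nodes.
\end{proposition}

\begin{IEEEproof}
It suffices to treat leader election, and we may assume $k=\lfloor n/4\rfloor\ge1$. Suppose that an algorithm takes $T<k\log(2N/n)$ steps on all such graphs. For each label $v$, let $a_v\in\mathbb F_2^T$ indicate the steps in which $v$ transmits if it never receives a message.

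Any set of at least $N/2$ labels has at least
\[
 (N/(2k))^k\ge(2N/n)^k>2^T
\]
subsets of size $k$. Two of these have the same sum of vectors $a_v$. Their symmetric difference $S$ satisfies $2\le|S|\le n/2$ and $\sum_{v\in S}a_v=0$. Choose one such set $S_1$, and then another such set $S_2$ among the remaining labels.

Run the algorithm on the complete graphs on $S_1$, on $S_2$, and on $S_1\cup S_2$. By induction on the steps, the number of transmitters is always even and nobody receives anything. Each node therefore makes the same decision in all the executions that contain it. There is one leader in $S_1$ and one in $S_2$, so there are two in $S_1\cup S_2$, a contradiction.
\end{IEEEproof}

\section{System Design}\label{sec:system}

We now describe the full algorithm. It begins with neighbor discovery and six exchanges. After these, each node knows the neighbor lists of all nodes within distance six of it. We call this information its \emph{view}. Set
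\[
 \gamma=\lceil n^{1/20}\rceil\ge2,\qquad \Delta=\gamma^2 .
\]
A node is \emph{heavy} if its degree is at least $\Delta$, and \emph{light} otherwise. Let $D$ consist of the heavy nodes and their neighbors. A \emph{region} is a connected component of the induced graph $G[D]$.

No edge joins two different regions. Also, a path of length at most two between heavy nodes lies in $D$, so its endpoints belong to the same region.

\subsection{Regions}

We first elect one node in each region. Candidates explore their regions with tokens, and each heavy node visited accounts for more than $\Delta$ nodes. This gain is polynomial in $n$, which is why a constant number of elimination phases will be enough.

For a heavy node $c$ and an integer $p\ge1$, the \emph{$p$-walk} of $c$ is the following depth-first search. A token carries a set $P$ of \emph{centers}, initially $\{c\}$, together with their views and the state of the search. Suppose that the token is at a center $u$ and that $|P|<p$. It looks for a heavy node $v$ such that
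\begin{itemize}
\item $v$ is within distance five of $u$ in $G[D]$, and
\item $v$ is at distance at least three in $G$ from every center.
\end{itemize}
If there is one, the token moves to $v$ along a shortest path in $G[D]$ and adds $v$ to $P$. If there is none, or if $|P|=p$, the token returns to the center from which $u$ was added. The walk ends when the token would return from $c$.

The views in the token suffice for these decisions, and ties are broken by labels. The walk has at most $10(p-1)$ hops. We denote its final set of centers by $P(c)$ and call the walk \emph{complete} if $|P(c)|<p$.

\begin{proposition}\label{prop:walk}
Let $R$ be the region of $c$, and suppose that the $p$-walk of $c$ is complete. Then every heavy node of $R$ is within distance two of $P(c)$, and the returning token determines $G[R]$.
\end{proposition}

\begin{IEEEproof}
Let $X$ be the set of heavy nodes within distance two of $P(c)$. Suppose that a heavy node $z\in R$ lies outside $X$. Take a path from $c$ to $z$ in $R$. Represent each heavy node on this path by itself, and each light node by one of its heavy neighbors.

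There are two consecutive representatives $x\in X$ and $v\notin X$. They are within distance three in $G[D]$. Hence $v$ is within distance five, in $G[D]$, of some center $u$. Moreover, $v$ is at distance at least three from all centers. The token could therefore not have returned from $u$, a contradiction.

It follows that every node of $R$ is within distance three of a center. The views of the centers give the neighbor list of each such node and show which of its neighbors lie in $D$. They therefore determine $G[R]$.
\end{IEEEproof}

The $p$-walks of up to $K$ nodes can be carried out by a cascade of size $K$ and width $10p$. In an attempt, a contender launches a new copy of its token. The holder transmits the token, addressed to the next node of the walk. If that node receives it, it forwards it in the next step. Otherwise this copy is lost. A node receives at most one message per step, so it never has two tokens to forward.

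A contender withdraws once a copy has finished the walk. The only attempt in a row always finishes, so Proposition~\ref{prop:cascade} applies. All walks are therefore carried out in
\begin{equation}\label{eq:walks}
 O\bigl(pK\log(2N)\bigr)
\end{equation}
steps. A lost copy follows an initial part of the same walk, so it adds no center outside $P(c)$.

\begin{proposition}\label{prop:heads}
In $O(f(n))$ steps, each region $R$ can elect exactly one node, its \emph{head}, which knows $G[R]$.
\end{proposition}

\begin{IEEEproof}
Initially every heavy node is a \emph{candidate}. For $i=0,1,\dots,19$, perform the following phase with $p=\gamma^i$. Marks from earlier phases are erased.
\begin{enumerate}
\item Every candidate $c$ carries out its $p$-walk and marks each node of $P(c)$ with the label $c$.
\item In two exchanges, each node learns all marks within distance two of it.
\item Every candidate repeats its walk and collects the marks known at its centers. It \emph{survives} if none of them is smaller than its own label.
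\item A survivor whose walk is complete becomes a head. The other survivors are the candidates of the next phase.
\end{enumerate}
In phase $0$ the walks have no hops, so no cascade is needed.

We first count the candidates. If $P(c)$ and $P(c')$ are within distance two for distinct candidates $c,c'$, then the larger of them does not survive. Hence all centers of all survivors have pairwise disjoint closed neighborhoods. Each of these neighborhoods has more than $\Delta$ nodes, and an incomplete walk has $p$ centers. At most $n/(p\Delta)$ candidates therefore pass to the next phase.

Thus phase $i\ge1$ starts with at most
\[
 K_i=\lfloor n/\gamma^{i+1}\rfloor
\]
candidates. We use cascades of size $K_i$, and skip the phase if $K_i=0$. By~\eqref{eq:walks} and~\eqref{eq:slack}, each cascade takes $O((n/\gamma)\log(2N))=O(f(n))$ steps. There are at most twenty phases, which proves the time bound. Since $\gamma^{21}>n$, no candidate is left at the end.

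It remains to show that each region gets exactly one head. We claim that a region always has either some candidates and no head, or one head and no candidates. This holds initially. Consider a region that has candidates at the start of a phase. Its centers learn only marks of candidates from the same region, so its smallest candidate survives.

Now suppose that a survivor $c$ in this region has a complete walk. By Proposition~\ref{prop:walk}, any other candidate $c'$ of the region is within distance two of $P(c)$. Since $c'\in P(c')$, the two cannot both survive. Hence $c$ is the only survivor of the region, which proves the claim. By the same proposition, $c$ knows the graph induced on its region.
\end{IEEEproof}

\subsection{Light Nodes}

Let $L$ be the subgraph induced by the light nodes. Its degrees are below $\Delta$. Two light nodes are \emph{rivals} if their distance in $L$ is one or two, so a node has at most $\Delta^2$ rivals.

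For a light node $v$, let $B_r(v)$ be the ball of radius $r$ around $v$ in $L$. The \emph{period} $\pi(v)$ is the smallest power of two that is at least $|B_4(v)|$. A node can compute its period from its view, and
\[
 \pi(v)\le2|B_4(v)|\le2\Delta^4 .
\]

\begin{proposition}\label{prop:light}
In $O(f(n))$ steps, every light node $v$ can choose a residue class modulo $\pi(v)$ so that the classes of any two rivals are disjoint sets of integers.
\end{proposition}

\begin{IEEEproof}
We first color the light nodes so that rivals get different colors, using the method of Linial~\cite{Linial}. Put $d=\Delta^2$. For every $Q\ge2$ there is a $(d,0)$-disjunct matrix with $Q$ columns and $O(d^2\log Q)$ rows. Indeed, a random matrix with $M$ rows and density $1/(d+1)$ fails to be $(d,0)$-disjunct with probability at most $Q^{d+1}\exp(-M/(3d+3))$.

Given a valid coloring with $Q$ colors, each node learns the colors of its rivals in two exchanges. Its new color is the first row that has a one in the column of its own color and zeros in the columns of its rivals' colors. Rivals again get different colors. Starting from the labels and applying this reduction twice, we obtain
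\[
 Q=O\bigl(\Delta^4(\log\Delta+\log\log(2N))\bigr)
\]
colors. The light nodes can now deliver messages to all their neighbors in $L$ by a \emph{sweep} of $Q$ steps, in which each transmits at the step given by its color. Heavy nodes stay silent.

Go through all pairs of a possible period and a color, in order of nondecreasing period. In the turn of a pair, each node with that period and color chooses a class disjoint from those already chosen by its rivals. No two nodes that choose in the same turn are rivals. Two sweeps then inform their rivals of the choices.

We must check that a node $v$ always finds a free class. Let $u$ be a rival that has already chosen. Then $\pi(u)$ divides $\pi(v)$, so $u$ rules out exactly a fraction $1/\pi(u)$ of the classes modulo $\pi(v)$. Moreover, $B_2(v)\subseteq B_4(u)$, so $\pi(u)\ge|B_2(v)|$. The total fraction ruled out is at most
\[
 \frac{|B_2(v)|-1}{|B_2(v)|}<1 .
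\]

There are $O(Q\log\Delta)$ turns of $2Q$ steps each. We have $\Delta\le4n^{1/10}$ and $(\log\log(2N))^2=O(\log(2N))$. The turns therefore take $O(n^{9/10}\log(2N))$ steps in total, which is $O(f(n))$ by~\eqref{eq:slack}. The coloring used four exchanges.
\end{IEEEproof}

\subsection{Dissemination}

The last stage alternates between two schedules. Whenever a node transmits, it includes all rumors that it knows.

\begin{itemize}
\item \emph{Even steps.} Each head sends a token repeatedly around an Euler tour of a spanning tree of its region. The token carries the tour and makes one hop in each even step. Only token holders transmit.
\item \emph{Odd steps.} In step $2j+1$, the light nodes whose residue class contains $j$ transmit. All other nodes listen.
\end{itemize}

\begin{proposition}\label{prop:spread}
Within $44n$ steps of this stage, every node knows every rumor.
\end{proposition}

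\begin{IEEEproof}
In an even step each region has one transmitter, and no edge joins different regions. Every token hop therefore succeeds. A rumor known at some node of a region $R$ is picked up within one tour and delivered throughout $R$ within one more. A tour has $2(|R|-1)$ hops, so this takes at most $8|R|$ steps.

Suppose that a light node $u$ transmits in an odd step, and let $v$ be a neighbor of $u$ in $L$. The node $v$ and its other light neighbors are rivals of $u$, so they listen. Heavy nodes listen too. Hence $v$ receives the message. A rumor known at $u$ thus crosses the edge $uv$ within $2\pi(u)\le4|B_4(u)|$ steps.

Let $G^*$ be obtained from $G$ by contracting each region to a single vertex. Given nodes $x$ and $y$, take a shortest path in $G^*$ from the vertex containing $x$ to the vertex containing $y$. Let its $i$th edge come from the edge $u_iv_i$ of $G$, directed along the path. Different regions are not adjacent, so one of $u_i,v_i$ lies outside $D$. Both are therefore light. The rumor of $x$ reaches $y$ within
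\[
 \sum_R 8|R|+\sum_i4|B_4(u_i)|
\]
steps, where $R$ ranges over the regions on the path.

The regions are disjoint, so the first sum is at most $8n$. If $B_4(u_i)$ and $B_4(u_j)$ intersect, then $u_i$ and $u_j$ are within distance eight in $G$. Contraction does not increase distances, and the path is shortest, so $|i-j|\le8$. Each node therefore lies in at most nine of these balls, and the second sum is at most $36n$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Run neighbor discovery, the six initial exchanges, and the procedures of Propositions~\ref{prop:heads}, \ref{prop:light} and~\ref{prop:spread}. Each part takes $O(f(n))$ steps. Every node adds its label and its neighbor list to its rumor. At the end all nodes know $G$ and all rumors, and they elect the smallest label. The lower bound is Proposition~\ref{prop:lower}.
\end{IEEEproof}

\subsection{Unknown Network Size}

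The threshold decoder never confirms a node wrongly, even when there are too many contenders. This allows us to remove the assumption that $n$ is known.

\begin{proposition}
Suppose that the nodes know $N$ but are given no other bound on the network size. On a network with $n\ge2$ nodes, gossiping and leader election can be solved in $O(f(n))$ steps, with all nodes stopping together.
\end{proposition}

\begin{IEEEproof}
Run the algorithm from scratch with the guesses $m=\min\{2^j,N\}$, for $j=1,2,\dots$, in place of $n$. If a guess is too small and a node cannot follow an instruction, it listens instead.

After neighbor discovery, insert one modified exchange. Confirmed nodes replay their transmissions with the message ``confirmed'', while unconfirmed nodes complain in every step. A node that receives ``confirmed'' has no unconfirmed neighbor. By Proposition~\ref{prop:confirm}, its neighbor list is then complete, and it declares this list \emph{certified}. Only certified lists are added to the rumors.

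Suppose that a node holds a nonempty collection of certified lists, and that every label occurring in them has its own list in the collection. Since $G$ is connected, the node then knows $G$ and hence $n$. It continues to take part until the end of the first guess $m\ge n$, and then stops. In that guess all lists are certified and gossiping succeeds, so every node stops at its end. This guess is at most $2n$, and~\eqref{eq:sum} bounds the total time by $O(f(n))$.
\end{IEEEproof}

\section{Conclusion}\label{sec:conclusion}

We determined the deterministic complexity of gossiping and leader election in undirected radio networks without collision detection. With at most $n$ nodes and labels in $[N]$, it is $\Theta(n\log(2N/n))$. The algorithm treats delivery of a message as a group test with a bounded number of inactive contacts, which yields exact knowledge of all neighborhoods. A constant number of exchanges between neighbors, together with cheaper token walks and sweeps, then produces a schedule that spreads all rumors in linear time.

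The result assumes a simultaneous start and unrestricted messages, and the matrices come from the probabilistic method. We leave open whether the same bound can be reached with explicit matrices, or when nodes wake up at arbitrary times without a common clock.

\end{document}
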